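\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\aaa}{\mathbb{A}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ls}[1]{(\!(#1)\!)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
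\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Zero-cycles and higher local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Chow group of zero-cycles of any variety over a higher local field is finite modulo every integer invertible in the last residue field. The same holds for Suslin homology in degree zero. In particular, a smooth projective rationally connected variety over $\cc\ls{t_1}\cdots\ls{t_m}$ or $\rr\ls{t_1}\cdots\ls{t_m}$ has only finitely many classes of zero-cycles of degree zero. We also show that finiteness statements of this kind for Fano hypersurfaces imply the corresponding ones for all smooth projective varieties.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective rationally connected variety over a field $K$. The group $A_0(X)$ of zero-cycles of degree zero modulo rational equivalence is killed by a positive integer. For which fields is it always finite? This is one of the basic questions on the arithmetic of such varieties; see the survey of Colliot-Th\'el\`ene \cite{CTsurvey}. It is a special case of the question whether $\CH_0(X)/n$ is finite for an arbitrary variety $X$.

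Over a real closed field the answer is positive, by Colliot-Th\'el\`ene and Ischebeck \cite{CTI}. Saito and Sato \cite{SS} treated henselian discretely valued fields with finite or separably closed residue field, for $n$ invertible in the residue field. Their assumption on the reduction is removed by Gabber's alterations; see \cite{CTbourbaki}. Kerz, Esnault and Wittenberg \cite{KEW} extended the underlying restriction theorem to perfect residue fields, which leads to finiteness results when the residue field is itself local. To my knowledge, the finiteness was not known for longer towers of discrete valuations. We prove it for towers of any length.

By a {\it higher local field} we mean a field $K=K_m$ such that, for $1\leq i\leq m$, the field $K_i$ is complete for a discrete valuation with residue field $K_{i-1}$, and the {\it last residue field} $K_0$ is finite, algebraically closed or real closed. Write $h_0(X)$ for the Suslin homology of $X$ in degree zero. It surjects onto $\CH_0(X)$. The following is part of Theorem \ref{hlf}.

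\begin{thm}
Let $X$ be any variety over a higher local field, and let $n$ be invertible in the last residue field. Then $h_0(X)/n$ and $\CH_0(X)/n$ are finite.
\end{thm}

Consequently, $A_0(X)$ is finite for every smooth projective rationally connected variety over $\cc\ls{t_1}\cdots\ls{t_m}$ or $\rr\ls{t_1}\cdots\ls{t_m}$ (Corollary \ref{rc}). In contrast, Koll\'ar \cite{Ko} showed that the set of $R$-equivalence classes can be infinite already over $\rr\ls{t}$. If the last residue field has characteristic $p>0$, we obtain the finiteness of the prime-to-$p$ part of $A_0(X)$. We prove nothing about the $p$-primary part.

One cannot reach these conclusions for rationally connected varieties without proving something about all varieties. We show that, for any smooth projective $Y$ in characteristic zero and any prime $p$, the group $\CH_0(Y)/p$ is a direct summand of $\CH_0(X)/p$, where $X$ is a smooth Fano hypersurface over a purely transcendental extension, or over an iterated Laurent series field (Theorem \ref{univ}).

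The main theorem is proved by induction on $m$. Zero-cycles on a projective variety are governed by the Suslin homology of an open part of the special fibre, so the induction has to include open varieties. These bring a new difficulty: no model of finite type contains all of their closed points. We resolve it by showing that, modulo a prime $\ell$, points close to the boundary can be pulled back into a fixed bounded set, whatever their degree (Claim \ref{bounded}). The remaining steps adapt known methods to models that are not proper. They are the rigidity argument of Suslin and Voevodsky \cite{SV}, the lifting of zero-cycles due to Bloch (appendix to \cite{EW}) and to Kerz, Esnault and Wittenberg \cite{KEW}, and the moving of one-cycles as in \cite{SS} and \cite{GLL}. We prove these steps in the form needed here.

Section \ref{two} contains the inductive theorem. Section \ref{three} treats Fano hypersurfaces. In Section \ref{four} we start the induction and give the applications to Chow groups and to rationally connected varieties.

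\section{The main theorem}
\label{two}

A {\it variety} is a reduced separated scheme of finite type over a field, and a {\it curve} is a variety of pure dimension one. For a curve $C$, let $\overline{C}$ be the compactification which is regular at the points of $\infty=\overline{C}\setminus C$. An invertible rational function on $C$ is {\it admissible} if it is regular and equal to $1$ at every point of $\infty$.

\begin{defi}
For a variety $U$, the group $h_0(U)$ is the quotient of the group of zero-cycles on $U$ by the cycles $\nu_*\dv(f)$, where $\nu:C\to U$ is a morphism from a regular curve and $f$ is admissible on $C$. For a prime $\ell$, a field $F$ is {\it $\ell$-small} if $h_0(U)/\ell$ is finite for every variety $U$ over $F$.
\end{defi}

By \cite[Theorem 5.1]{Sch}, this group is the Suslin homology $H_0^S(U)$. We use only the definition above. It is covariant for all morphisms. The relations with $\nu$ finite suffice: a constant $\nu$ contributes zero, and a non-constant one becomes finite after it is extended to the largest possible open subset of $\overline{C}$. For a non-reduced scheme, $h_0$ means that of its reduction.

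\begin{exa}
We have $h_0(\gm)=\zz\oplus F^*$. So a number field is not $\ell$-small for any $\ell$.
\end{exa}

We will use two elementary facts.
\begin{itemize}
\item[(a)] If $U'\subset U$ is open, then $h_0(U')\oplus h_0(U\setminus U')\to h_0(U)$ is surjective.
\item[(b)] Let $U'\to U$ be a proper generically finite morphism of degree $\delta$ between integral varieties, with $U$ regular. For every closed point $x\in U$, the cycle $\delta[x]$ is the push-forward of a zero-cycle on the fibre over $x$.
\end{itemize}
The first is clear. For the second, apply to $[U']$ the refined Gysin map of the regular embedding $x\hookrightarrow U$ \cite[Theorem 6.2]{Fu}.

We also need the following two forms of Gabber's theorem \cite[Theorems 2.1 and 2.4]{IT}. An {\it $\ell'$-alteration} is a projective surjective morphism of integral schemes which is generically finite of degree prime to $\ell$.
\begin{itemize}
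\item[(G1)] Let $V$ be an integral projective variety over a field $F$ of characteristic different from $\ell$, and let $V'\subset V$ be a dense open subset. There is an $\ell'$-alteration $X\to V$, with $X$ smooth over a finite extension $F'$ of $F$, such that the preimage of $V\setminus V'$ is the support of a strict normal crossing divisor relative to $F'$.
\item[(G2)] An integral affine scheme which is flat and of finite type over a complete discrete valuation ring, with $\ell$ invertible in the ring, has an $\ell'$-alteration with regular source.
\end{itemize}

\begin{thm}
\label{Main}
Let $K$ be a complete discretely valued field with residue field $k$, and let $\ell$ be a prime invertible in $k$. If $k$ is $\ell$-small, then so is $K$.
\end{thm}

Let $A$ be the valuation ring of $K$, let $\pi$ be a uniformizer, and let $v$ be the valuation of $\overline{K}$ with $v(\pi)=1$. By an {\it $A$-curve} we mean a flat separated $A$-scheme of finite type whose special fibre has pure dimension one. All the relations between zero-cycles that we need come from the next lemma, which is a form of the rigidity argument of \cite{SV}.

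\begin{lem}
\label{rigid}
Let $\cC$ be an $A$-curve with reduced special fibre $C$. Let $\cZ$ be a difference of effective Cartier divisors on $\cC$ which are finite over $A$. Suppose that $\cZ|_C=\dv(f)$ as Cartier divisors, with $f$ admissible. Then $[\cZ_K]=0$ in $h_0(\cC_K)/\ell$.
\end{lem}

\begin{proof}
First let $E$ be a curve over a field in which $\ell$ is invertible, with inclusions $j:E\to\overline{E}$ and $i:\infty\to\overline{E}$. Put $G=\ker(\gm\to i_*\gm)$. The group $H^1(\overline{E},G)=\Pic(\overline{E},\infty)$ consists of the Cartier divisors on $E$ modulo the divisors of admissible functions. The sequence of \'etale sheaves
$$
0\longrightarrow j_!\mu_\ell\longrightarrow G\stackrel{\ell}{\longrightarrow}G\longrightarrow 0
$$
is exact. So the Kummer class of a Cartier divisor in $H^2_c(E,\mu_\ell)=H^2(\overline{E},j_!\mu_\ell)$ vanishes exactly when the divisor is divisible by $\ell$ in $\Pic(\overline{E},\infty)$.

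Now remove from $\cC$ the irreducible components which miss the special fibre. They miss $\cZ$ as well, and $\cC_K$ becomes of pure dimension one. Choose a compactification $j:\cC\to\overline{\cC}$ over $A$. The support of $\cZ$ is closed in $\overline{\cC}$. So its Kummer class with supports defines a class $\cl(\cZ)\in H^2(\overline{\cC},j_!\mu_\ell)$. By proper base change, restriction to the special fibre is an isomorphism
$$
H^2(\overline{\cC},j_!\mu_\ell)\cong H^2_c(C,\mu_\ell).
$$
It sends $\cl(\cZ)$ to the class of $\dv(f)$, which is zero. Hence $\cl(\cZ)=0$.

Let $\nu_i:E_i\to\cC_K$ be the normalizations of the irreducible components, and let $m_i$ be their multiplicities. Each $\nu_i$ is finite, so $\nu_i^*\cZ_K$ has trivial class in $H^2_c(E_i,\mu_\ell)$. It is therefore divisible by $\ell$ in $h_0(E_i)$. Finally, $[\cZ_K]=\sum_i m_i\,\nu_{i*}[\nu_i^*\cZ_K]$ as cycles.
\end{proof}

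\begin{proof}[Proof of Theorem \ref{Main}]
Let $U$ be a variety over $K$. By (a) and noetherian induction, we may assume that $U$ is integral, regular and affine. We bound $h_0(U)/\ell$ in three steps.

\medskip
\noindent
{\bf\underline{Step 1}:} We move all points into a bounded set.

A set of closed points of an affine variety is {\it bounded} if the valuation of every regular function is bounded below on it. A morphism of affine varieties takes bounded sets to bounded sets.

\begin{claim}
\label{bounded}
The group $h_0(U)/\ell$ is generated by a bounded set of closed points.
\end{claim}

\begin{proof}
Apply (G1) to a projective closure of $U$. We get a proper morphism $U'=X\setminus D\to U$, where $X$ is smooth and projective over a finite extension of $K$, and $D$ is a relative strict normal crossing divisor. By (b), the map $h_0(U')/\ell\to h_0(U)/\ell$ is surjective. So it is enough to generate $h_0(U')/\ell$ by finitely many sets, each bounded in some affine open subset of $U'$. For this purpose we may replace $K$ by the finite extension.

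Cover $X$ by finitely many charts $X_j=\{F_j\neq 0\}$, where the $F_j$ are forms of the same degree, such that each chart has \'etale coordinates $z_1,\ldots,z_d$ with $D\cap X_j=\{z_1\cdots z_r=0\}$. Here $r$ depends on the chart. We can write
$$
X_j=\{P_1=\cdots=P_e=0\}\subset\aaa^d_z\times\aaa^e_w,
$$
with the matrix $J=(\partial P/\partial w)$ invertible on $X_j$. By the Nullstellensatz, $\min_j v(F_j(x))$ is bounded above as $x$ runs over primitive vectors representing points of $X(\overline{K})$. Hence, after multiplying the coordinates $z,w$ by a power of $\pi$, every point of $X(\overline{K})$ has integral coordinates in at least one chart. We may also assume that the $P_i$ have coefficients in $A$. The entries of $J^{-1}$ are regular functions. So there is an integer $b\geq 0$ such that $\pi^bJ(x)^{-1}$ is integral at every integral point $x$ of every chart. Put $M=2b+2$.

Let $L/K$ be a finite extension with valuation ring $B$, and let $x\in U'(L)$ be integral in $X_j$. Write $[x]$ for the push-forward of $[\Spec L]$. Suppose that $v(z_i(x))>M+\ell$ for some $i\leq r$, say for $i=1$. We will construct a point $x'\in U'(L)$, integral in $X_j$, with
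\begin{equation}
\label{move}
z_1(x')=\pi^{-\ell}z_1(x),\qquad z_i(x')=z_i(x)\ \ (i>1),\qquad [x']=[x]\ \text{ in }h_0(U')/\ell.
\end{equation}

In the equations $P$, substitute
$$
z_1=\pi^M\zeta,\qquad z_i=z_i(x)\ \ (i>1),\qquad w=w(x)+\pi^{b+1}\omega.
$$
Since $P(x)=0$ and $z_1(x)\in\pi^MB$, the result is congruent to $\pi^{b+1}J(x)\omega$ modulo $\pi^{2b+2}B[\zeta,\omega]$. Multiplying by $\pi^{-b-1}J(x)^{-1}$, we obtain equations
$$
\omega+\pi R(\zeta,\omega)=0,\qquad R\in B[\zeta,\omega]^e.
$$
Let $\cT$ be the $B$-scheme they define. It is \'etale over the affine line with coordinate $\zeta$, and this map is an isomorphism modulo $\pi$. There is a morphism $\cT_L\to X_j$ which sends $\{\zeta\neq 0\}$ into $U'$. By Hensel's lemma, each $\beta\in B$ lifts to a unique $B$-point of $\cT$. Its image $x_\beta\in X_j(L)$ is integral. We have $x=x_\alpha$ for $\alpha=\pi^{-M}z_1(x)$. Put $\alpha'=\pi^{-\ell}\alpha$ and $x'=x_{\alpha'}$. Note that $v(\alpha')>0$.

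Consider the polynomial
$$
\Phi(s,\zeta)=(1-s)(\zeta-\alpha)(\zeta-\pi)^\ell+s\,(\zeta-\alpha')(\zeta-\pi^2)^\ell .
$$
It is monic in $\zeta$ and reduces to $\zeta^{\ell+1}$ over the residue field of $B$. Hence $\cC=\{\Phi=0\}\subset\cT\times\aaa^1_s$ is an $A$-curve, and its reduced special fibre is the affine line with coordinate $s$. Moreover, $\Phi(s,0)=(-1)^{\ell+1}\alpha\pi^\ell$ is a non-zero constant. So $\zeta$ is invertible on $\cC_K$, and $\cC_K$ maps to $U'$.

For $i=0,1$, let $\cZ_i$ be the connected component of $\{s=i\}\subset\cC$ which meets the special fibre. Since $B$ is henselian, $\cZ_i$ is finite over $B$ and maps isomorphically onto $\Spec B[\zeta]/\Phi(i,\zeta)$. The restriction of $\cZ_0-\cZ_1$ to the reduced special fibre is the divisor of the admissible function $s/(s-1)$. Lemma \ref{rigid} gives
$$
[x_\alpha]+\ell[x_\pi]=[x_{\alpha'}]+\ell[x_{\pi^2}]\qquad\text{in }h_0(U')/\ell .
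$$
This proves (\ref{move}).

Start with any closed point of $U'$ and repeat this operation. After finitely many steps we reach an integral point of some $X_j$ with $v(z_i)\leq M+\ell$ for all $i\leq r$. Such points form a bounded subset of $X_j\cap U'=X_j\setminus\{z_1\cdots z_r=0\}$.
\end{proof}

\noindent
{\bf\underline{Step 2}:} We lift zero-cycles from the special fibre of a regular model.

Let $\cW$ be a regular flat separated $A$-scheme of finite type, with reduced special fibre $Y_\cW$. Let $y$ be a regular closed point of $Y_\cW$. A {\it lift} of $y$ is a closed subscheme $Z\subset\cW$, finite and flat over $A$, with $Z\cap Y_\cW=y$ as schemes. If $g_1,\ldots,g_e\in\cO_{\cW,y}$ restrict to a regular system of parameters of $Y_\cW$ at $y$, then $\Spec\cO_{\cW,y}/(g_1,\ldots,g_e)$ is a lift. Conversely, the ideal of a lift contains such elements $g_i$, with any prescribed restrictions of this kind. They generate the ideal, because they generate a prime ideal of the same height.

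\begin{claim}
\label{indep}
The class $\lambda_\cW(y)=[Z_K]\in h_0(\cW_K)/\ell$ does not depend on the lift $Z$. If $\varphi:\cW'\to\cW$ is smooth, separated and of finite type, and $y'$ is a closed point over $y$, then
$$
\varphi_*\lambda_{\cW'}(y')=[k(y'):k(y)]\cdot\lambda_\cW(y).
$$
\end{claim}

\begin{proof}
Let $Z,Z'$ be two lifts. Choose their equations $g_i$ and $g_i'$ with the same restrictions to $Y_\cW$. Take a neighbourhood $W$ of $y$ on which these equations are defined and cut out only $y$ on $Y_\cW$. Define $\cC\subset W\times\aaa^1_s$ by
$$
(1-s)g_i+sg'_i=0,\qquad i=1,\ldots,e.
$$
Its intersection with $Y_\cW\times\aaa^1$ is $y\times\aaa^1$, and it is regular of dimension two along this line. So $\cC$ is an $A$-curve. Lemma \ref{rigid}, applied to $Z\times\{0\}-Z'\times\{1\}$ and $f=s/(s-1)$, gives $[Z_K]=[Z'_K]$.

For the second statement, complete the $\varphi^*g_i$ to equations of a lift of $y'$. This lift is finite and flat over $Z$, of degree $[k(y'):k(y)]$.
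\end{proof}

Now let $\cU$ be an integral regular scheme, flat and quasi-projective over $A$, and put $Y=Y_\cU$. Choose an affine open subset $\cU^\circ\subset\cU$ such that $Y^\circ=Y\cap\cU^\circ$ is regular and dense in $Y$.

\begin{claim}
\label{lift}
The map $y\mapsto\lambda_\cU(y)$ induces a homomorphism
$$
\lambda:h_0(Y^\circ)/\ell\longrightarrow h_0(\cU_K)/\ell .
$$
\end{claim}

\begin{proof}
Let $\nu:C\to Y^\circ$ be a finite morphism from a connected regular curve, and let $f$ be admissible on $C$. Factor $\nu$ through a closed embedding $C\subset Y^\circ\times\aaa^N$. Let $I$ be the ideal of $C$ in the affine scheme $\cU^\circ\times\aaa^N$. The conormal module $P$ of $C$ in $Y^\circ\times\aaa^N$ is projective, so the surjection $I/I^2\to P$ has a section.

By \cite[Tag 07M5]{St}, there is an affine \'etale scheme $\cW$ over $\cU^\circ\times\aaa^N$, in which the preimage of $C$ maps isomorphically onto $C$, and on which $P$ extends to a finite projective module $\widetilde{P}$. Lift the section to a map $\widetilde{P}\to I\cO_\cW$, and let $\cC\subset\cW$ be its zero scheme. At a point of $C$, a basis of $\widetilde{P}$ gives elements which, together with an equation of $Y_\cW$, generate $I\cO_\cW$ and form part of a regular system of parameters. So $\cC$ is regular of dimension two along $C$, and $\cC\cap Y_\cW=C$ near $C$. Remove the rest of the special fibre of $\cC$. Then $\cC$ is an $A$-curve with reduced special fibre $C$.

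Write $\dv(f)=\sum n_c[c]$. Lifting a local parameter of $C$ at $c$ to $\cC$, we get a Cartier divisor $Z_c\subset\cC$ which is a lift of $c$ in $\cW$. By Lemma \ref{rigid}, we have $\sum n_c\lambda_\cW(c)=0$. Push this relation forward along the smooth morphism $\cW\to\cU$. By Claim \ref{indep}, it becomes $\lambda_\cU(\nu_*\dv(f))=0$.
\end{proof}

\noindent
{\bf\underline{Step 3}:} We express integral points through lifts.

A closed point $x\in\cU_K$ is {\it integral on $\cU$} if it extends to a morphism $\Spec B\to\cU$, where $B$ is the valuation ring of $K(x)$.

\begin{claim}
\label{integral}
If $x$ is integral on $\cU$, then $[x]$ lies in the image of $\lambda$.
\end{claim}

\begin{proof}
The ring $B$ is finite over $A$. Choosing generators, we embed $Z=\Spec B$ as a closed subscheme of $\cU\times\aaa^N$, with $N\geq 1$. Let $y$ be its closed point. Both schemes are regular. So $y$ has an affine neighbourhood $\cW$, of relative dimension $e$, in which the ideal $I$ of $Z$ has $e$ generators $g_1,\ldots,g_e$. Let $Y_\cW^\circ\subset Y_\cW$ be the preimage of $Y^\circ$. It is regular and dense.

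Suppose first that $k$ is infinite. Let $u_0=1,u_1,\ldots,u_t$ generate the $A$-algebra $\cO(\cW)$. The functions $g_iu_j$ define an immersion of $Y_\cW\setminus\{y\}$ into a projective space over $k$. Over an infinite field, a general hyperplane section of a regular quasi-projective scheme is regular \cite[Corollary 3.4.14]{FOV}. Hence we can choose successively $A$-linear combinations $h_1,\ldots,h_{e-1}$ of the $g_iu_j$ with the following properties:
\begin{itemize}
\item[(1)] they are linearly independent in $I\otimes k(y)$;
\item[(2)] they cut out a regular curve on $Y_\cW^\circ\setminus\{y\}$;
\item[(3)] they cut out a finite set on $Y_\cW\setminus Y_\cW^\circ$.
\end{itemize}
If $k$ is finite, take a prime $q$ not dividing $\ell\cdot[k(y):k]$. The same choice can be made over the $\zz_q$-extension of $k$, and so over a finite extension of degree $q^a$. We replace $\cW$ and $Z$ by their base changes to the corresponding unramified extension of $A$. Then $Z$ stays local, $\cW$ stays smooth over $\cU$, and the push-forward of $[Z_K]$ is multiplied by $q^a$. This does not affect the claim.

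Let $\cC=\{h_1=\cdots=h_{e-1}=0\}\subset\cW$. By (2) and (3), its special fibre has pure dimension one. Thus $h_1,\ldots,h_{e-1},\pi$ is a regular sequence along this fibre, and $\cC$ is an $A$-curve. By (1), $Z$ is a Cartier divisor on $\cC$. Let $C$ be the reduced special fibre, and let $\Sigma\subset C$ be the finite set consisting of $y$ and the points outside $Y^\circ_\cW$.

The Cartier divisor $Z|_C$ is principal on the semi-local ring of $\overline{C}$ at $\Sigma\cup\infty$. By the Chinese remainder theorem, it has there an equation $f$ which equals $1$ on $\infty$. Therefore
$$
Z|_C-\dv(f)=\sum_{c\in C\setminus\Sigma}n_c[c].
$$
By (2), near each such $c$ the scheme $\cC\cap Y_\cW$ is regular and coincides with $C$. As in the previous proof, we get a Cartier divisor $Z_c\subset\cC$ which is a lift of $c$ in $\cW$. Lemma \ref{rigid}, applied to $Z-\sum n_cZ_c$, gives $[Z_K]=\sum n_c\lambda_\cW(c)$. Push this forward to $\cU_K$ and use Claim \ref{indep}.
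\end{proof}

We can now finish the proof. Let $S$ be a bounded generating set from Claim \ref{bounded}. Multiply generators of the $K$-algebra $\cO(U)$ by a power of $\pi$, so that they take integral values on $S$. The $A$-algebra they generate defines an affine flat model $\cU_0$ of $U$, and all points of $S$ are integral on $\cU_0$. By (G2), there is an $\ell'$-alteration $\cU\to\cU_0$ of some degree $\delta$, with $\cU$ regular.

Let $x\in S$. By (b), the cycle $\delta[x]$ is the push-forward of a cycle on $\cU_K$ supported over $x$. The points of this cycle are integral on $\cU$, because $\cU\to\cU_0$ is proper. By Claim \ref{integral}, the composition
$$
h_0(Y^\circ)/\ell\stackrel{\lambda}{\longrightarrow}h_0(\cU_K)/\ell\longrightarrow h_0(U)/\ell
$$
is surjective. Its source is finite, since $k$ is $\ell$-small.
\end{proof}

\begin{rem}
The fields $K$ and $k$ may be imperfect, and their characteristics may differ. The model $\cU$ only has to be regular. Its special fibre may be non-reduced and need not have normal crossings.
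\end{rem}

\section{Zero-cycles on Fano hypersurfaces}
\label{three}

The next theorem shows that zero-cycles modulo a prime are no simpler on Fano hypersurfaces than on other varieties, once independent variables may be adjoined to the ground field. It combines two known devices. Colliot-Th\'el\`ene and Levine \cite{CTL} and Vishik \cite{Vi} replace a system of equations by one equation with transcendental coefficients. B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} degenerate a quartic to a quadric fibration in the normal directions of a subvariety.

\begin{thm}
\label{univ}
Let $Y$ be a connected smooth projective variety over a field $k$ of characteristic zero, and let $p$ be a prime. There are an integer $m$ and a smooth Fano hypersurface $X$ of degree $2p$ over $k(t_1,\ldots,t_m,t)$, containing the base change of $Y$, with the following property. For every field $F$ with
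$$
k(t_1,\ldots,t_m,t)\subset F\subset k\ls{t_1}\cdots\ls{t_m}\ls{t},
$$
the natural map $\CH_0(Y)/p\to\CH_0(X_F)/p$ is split injective.
\end{thm}

\begin{proof}
Using a Veronese embedding, place $Y$ in $\pp^N$, with $N>2\dim Y$ and $N\geq 2p$, so that its ideal sheaf $I$ is generated by quadrics $q_1,\ldots,q_m$. A general form $G$ of degree $2p$ vanishing on $Y$ defines a smooth hypersurface. Outside $Y$ this is Bertini's theorem. Along $Y$ it holds because these forms generate the bundle $(I/I^2)(2p)$, whose rank exceeds $\dim Y$. Define $X$ by
$$
t_1q_1^p+\cdots+t_mq_m^p+t^{p-1}G=0 .
$$
It is smooth, since it specializes to $\{G=0\}$, and it is Fano, since $2p\leq N$. Put $E=k\ls{t_1}\cdots\ls{t_m}$. It is enough to find a retraction for $F=E\ls{t}$.

Consider the deformation to the normal cone, that is, the relative spectrum of $\cO[I/t]$ over $\pp^N_{E[[t]]}$. Its generic fibre is $\pp^N_F$, and its special fibre is the normal bundle $\cN$ of $Y_E$. Let $\cX$ be the subscheme given by
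$$
\sum_i t_i(q_i/t)^p+G/t=0 .
$$
Its generic fibre is $X_F$. Its special fibre $\cX_0\subset\cN$ has equation $\sum t_i\bar{q}_i^{\,p}+\bar{G}=0$, where the bar denotes the induced linear form on the fibres of $\cN$. Let $\overline{\cX}_0$ be the closure of $\cX_0$ in $\pp(\cN\oplus\cO)$, and put $W=\overline{\cX}_0\setminus\cX_0$. On $W$ we have $\sum t_i\bar{q}_i^{\,p}=0$. The $\bar{q}_i$ have no common zero there, because the $q_i$ generate $I$.

Let $\Gamma=\zz^m$ be the value group of $E$. Let $E'$ be the residue field of a closed point of $W$, with value group $\Gamma'$. The equation $\sum t_iu_i^p=0$ has a non-zero solution in $E'$, so two of its non-zero terms have the same value. Hence the value of some $t_i/t_j$ with $i\neq j$ lies in $p\Gamma'$. It follows that $p$ divides $[\Gamma':\Gamma]$.

Let $\operatorname{sp}:\CH_0(Y_E)\to\CH_0(Y)$ be the composition of the $m$ specialization maps \cite[20.3]{Fu}. It sends the push-forward of $\Spec E'\to Y_E$ to $[\Gamma':\Gamma]$ times the push-forward of its reduction. So the composition
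$$
\CH_0(\overline{\cX}_0)\longrightarrow\CH_0(Y_E)\stackrel{\operatorname{sp}}{\longrightarrow}\CH_0(Y)/p
$$
kills $\CH_0(W)$, and factors through $\CH_0(\cX_0)$. Composing with the specialization $\CH_0(X_F)\to\CH_0(\cX_0)$, we obtain a map $\CH_0(X_F)/p\to\CH_0(Y)/p$. The scheme $\cX$ contains $Y_{E[[t]]}$, whose special fibre is the zero section of $\cN$. So this map is a retraction.
\end{proof}

\section{Some consequences}
\label{four}

\subsection{Higher local fields}

The induction starts from the following known cases.

\begin{prop}
\label{base}
A field $k$ which is algebraically closed, real closed or finite is $\ell$-small for every prime $\ell\neq\operatorname{char}(k)$.
\end{prop}

\begin{proof}
For a connected smooth curve $C$ with a rational point, the degree zero part of $\Pic(\overline{C},\infty)$ is the group of points of a semi-abelian variety $J$, the generalized Jacobian.

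Let $k$ be algebraically closed. Two closed points of an irreducible variety lie on an irreducible curve, and $J(k)$ is divisible for its normalization. So the two points have the same class modulo $\ell$.

Let $k$ be real closed. By the previous case, the non-real points of a variety $U$ give finitely many classes in $h_0(U)/\ell$. The set $U(k)$ has finitely many semialgebraic components. Two points of one component are joined by a semialgebraic path. This path is a finite union of arcs, each of which lifts to a smooth curve mapping to $U$. The difference of the ends of a lifted arc lies in the identity component of $J(k)$. That component is divisible, because multiplication by an integer has an open subgroup as its image. So each component of $U(k)$ gives a single class.

Let $k$ be finite. If $U$ is open in a connected smooth projective variety, the degree zero part of $h_0(U)$ is finite, by Schmidt and Spie{\ss} \cite{SSp}. The general case follows from (G1), (a) and (b) by noetherian induction.
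\end{proof}

For a variety $X$ over $K$ and $j\geq 0$, let $A_0(X,K^M_j)$ be the group of zero-cycles with coefficients in Milnor K-theory. It is the cokernel of the residue map
$$
\bigoplus_{\dim \overline{\{y\}}=1}K^M_{j+1}(K(y))\longrightarrow\bigoplus_{\dim\overline{\{x\}}=0}K^M_j(K(x)).
$$
For $j=0$ it is $\CH_0(X)$.

\begin{thm}
\label{hlf}
Let $X$ be any variety over a higher local field $K$, and let $n$ be invertible in the last residue field. Then $h_0(X)/n$, $\CH_0(X)/n$ and all the groups $A_0(X,K^M_j)/n$ are finite.
\end{thm}

\begin{proof}
It is enough to treat a prime $n=\ell$. By Proposition \ref{base} and Theorem \ref{Main}, the field $K$ is $\ell$-small. This is the statement for $h_0$.

Send a closed point $(x,a_1,\ldots,a_j)$ of $X\times\gm^j$ to the norm to $K(x)$ of the symbol $\{a_1,\ldots,a_j\}$. Consider a relation given by a curve $C\to X\times\gm^j$ and an admissible function $f$. Let $C'\subset\overline{C}$ be the largest open subset to which the map to $X$ extends. Then $C'\to X$ is proper. The symbol $\{f,a_1,\ldots,a_j\}$ has zero residue at the points of $C'\setminus C$, since $f=1$ there. So our relation goes to the push-forward of its boundary on $C'$. We obtain a surjection $h_0(X\times\gm^j)\to A_0(X,K^M_j)$, which proves the remaining statements.
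\end{proof}

\subsection{Rationally connected varieties}

Let $X$ be a smooth projective geometrically rationally connected variety over a field. Then $A_0(X)$ is killed by an integer $N>0$ \cite[Proposition 11]{CT05}. Since $\CH_0(X)\cong A_0(X)\oplus\zz$, the group $A_0(X)/n$ embeds into $\CH_0(X)/n$ for every $n$. Theorem \ref{hlf} now gives the following.

\begin{cor}
\label{rc}
Let $X$ be a smooth projective geometrically rationally connected variety over a higher local field. If the last residue field has characteristic zero, then $A_0(X)$ is finite. If it has characteristic $p>0$, then $A_0(X)$ is the direct sum of a finite group and a group killed by a power of $p$.
\end{cor}

Theorem \ref{univ} shows what it would take to remove the $p$-primary exception. Let $k$ be a $p$-adic field, and suppose that $A_0(X)$ is finite for all smooth Fano hypersurfaces of degree $2p$ over all the fields $k\ls{t_1}\cdots\ls{t_m}$. Then $\CH_0(Y)/p$ is finite for every smooth projective variety $Y$ over $k$.

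The same reasoning applies to finitely generated fields. We do not decide the finiteness question there, but we find that rational connectedness does not make it easier.

\begin{cor}
The following statements are equivalent, where $F$ runs over all finitely generated extensions of $\qq$.
\begin{itemize}
\item[$(1)$] $A_0(X)$ is finite for every smooth projective geometrically rationally connected variety $X$ over every such $F$.
\item[$(2)$] $A_0(X)$ is finite for every smooth Fano hypersurface $X$ over every such $F$.
\item[$(3)$] $\CH_0(Y)/n$ is finite for every $n\geq 1$ and every smooth projective variety $Y$ over every such $F$.
\end{itemize}
\end{cor}

\begin{proof}
Smooth Fano varieties in characteristic zero are rationally connected \cite{Ca}, \cite{KMM}, so (1) implies (2). By Theorem \ref{univ}, (2) implies (3) for prime $n$, and hence for all $n$. Finally, (3) implies (1) because $A_0(X)$ embeds into $\CH_0(X)/N$.
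\end{proof}

\end{document}
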